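# Dyer's conjectures on biclosed sets for Coxeter groups without (3,3,m) triangles

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dyer conjectured that the biclosed sets of positive roots of a Coxeter group form a complete lattice whose maximal chains come from reflection orders. This was known in finite type, in affine type and in rank three. We prove both conjectures in every finite rank, provided the group avoids one explicit family of reflection triangles. The result covers all simply-laced, right-angled and universal Coxeter groups, and all Weyl groups of symmetrizable Kac–Moody algebras. For the last class we also prove the Barkley–Speyer conjecture on suitable orders.

## 1. Introduction

Let $(W,S)$ be a Coxeter system of finite rank with labels $m_{st}$. Let $\Phi$ be its root system, with linearly independent simple roots and bilinear form $(\alpha_s,\alpha_t)=-2\cos(\pi/m_{st})$. When $m_{st}=\infty$, any value $\le-2$ is allowed. Thus $(y,y)=2$ and $s_y\gamma=\gamma-(y,\gamma)y$ for every root $y$.

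A root is *between* two linearly independent roots if it is a strictly positive combination of them. Let $B\subseteq I\subseteq\Phi^+$. Then $B$ is *closed in $I$* if it contains every root of $I$ between two of its elements. It is *coclosed* if $I\setminus B$ is closed, and *biclosed* if both hold. By default $I=\Phi^+$. The finite biclosed sets are the inversion sets, so inclusion of biclosed sets extends the weak order.

Dyer made the following conjectures [D5, §§2.2, 2.5], which go back to [D3, D4].

- **(L)** The closure of a coclosed set is biclosed. Consequently the biclosed sets form a complete lattice, with join given by the closure of the union.
- **(A)** Every maximal chain of biclosed sets is the set of initial sections of a total order on $\Phi^+$, that is, of a reflection order. In particular, every biclosed set is an initial section of a reflection order.

**Previous results.** The finite case is classical, and Dyer [D5] treated bounded joins and cofinite closures. Wang [W] proved the lattice property in affine rank three. Barkley and Speyer [BS] proved the lattice property and (A) in all affine types, where (A) is also unpublished work of Dyer. Barkley, Defant, Hersh, McCammond, McConville and Speyer proved both in rank three [B+], after first treating the universal group of rank three. To my knowledge, neither was known for any irreducible group of rank at least four that is neither finite nor affine.

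**New results.** An *exceptional triangle* is a triple of roots with pairwise products
$$-1,\quad -1,\quad -2\cos(\pi/m),\qquad 4\le m<\infty,\tag{1}$$
such that any two of the three reflections generate a parabolic subgroup.

**Theorem 1.** *If $\Phi$ has no exceptional triangle, then (L) and (A) hold.*

**Corollary 2.** *Suppose no conjugacy class of simple reflections contains both a pair with label $3$ and a pair with finite label $\ge4$. Then (L) and (A) hold. In particular they hold, in every finite rank, for:*

1. *all groups with labels in $\{2,3,\infty\}$;*
2. *all Weyl groups of symmetrizable Kac–Moody algebras;*
3. *all groups with no label equal to $3$.*

*Proof.* The three reflections of an exceptional triangle are conjugate, and its parabolic subgroups are conjugate to standard ones. This gives the criterion. In case 2, conjugate simple roots have equal length in the Kac–Moody normalization, whereas a label $4$ or $6$ joins roots of different lengths. ∎

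I do not settle the conjectures for groups containing an exceptional triangle.

**Method.** Our argument parallels one of Reading and Speyer [RS, Lemmas 2.6 and 2.11]. They reduce a global join property to a local one: two possible one-element extensions can be made simultaneously. They then exclude the obstruction by finding two roots with product $\le-2$ inside a finite inversion set.

We work with sign patterns on the roots of bounded height. Section 4 analyses two incompatible one-root extensions and produces a triangle of roots. Section 5 eliminates every such triangle except (1), with the Reading–Speyer finiteness argument as a main tool. The reduction to rank three in Section 3 is due to Barkley and Speyer [BS]. We include its proof in the generality needed here.

## 2. Heights

We use the following standard facts.

**(S1)** [D1, D2, H] The roots of a reflection subgroup form a root system, called a subsystem. Its simple roots have pairwise products in
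$$\mathcal P=\{-2\cos(\pi/l):l\ge2\}\cup(-\infty,-2].$$
A subgroup generated by $r$ reflections has at most $r$ simple roots. The roots in a plane spanned by roots form a dihedral subsystem, which we call a *pencil*. Its *order* is its number of positive roots. A finite pencil is the root system of a parabolic subgroup.

**(S2)** [Br, HLR] The nonzero coefficients of a root in the simple roots have absolute value at least $1$. A bounded set contains only finitely many roots.

**(S3)** [V] Let $\mathcal U$ be the set of linear functionals that are positive on all but finitely many positive roots. It is the interior of the Tits cone, so it is open, convex and $W$-stable. If $h\in\mathcal U$ is *regular*, meaning nonzero on all roots, then $\{h>0\}$ is a $W$-translate of $\Phi^+$.

We call $h(\gamma)$ the *height* of $\gamma$. When a regular $h$ is given, "positive" and "simple" refer to $h$.

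A *ball* is a set $\{\gamma\in\Phi:|h(\gamma)|<1\}$ with $h\in\mathcal U$. Sets of roots of bounded height are finite, locally uniformly in $h$. This follows from (S2), because $h-\varepsilon h_0\in\mathcal U$ for small $\varepsilon$, where $h_0$ is the sum of the coefficients.

For a root $y$, put
$$h_y=\tfrac12(h+h\circ s_y)=h-\tfrac12h(y)(y,\cdot)\in\mathcal U.$$
Then $h_y(y)=0$. Given a real number $u$, define $[0]=0$, $[1]=1$ and $[i+1]=u[i]-[i-1]$.

**Lemma 3.** *Let $h\in\mathcal U$, and let $y,y',\gamma$ be roots.*

*(a) If $\gamma$ is between $y,y'$ and $h(y),h(y')>0$, then $h(\gamma)>\min(h(y),h(y'))$. If $h$ is regular, the simple roots of a pencil are strictly lower than its other positive roots.*

*(b) Suppose $\gamma\ne\pm y$, $h(\gamma)>0$ and $h(\gamma)\ge|h(y)|$. Then $h_y(\gamma)>0$. If also $h(y)(y,\gamma)>0$, then $|h(s_y\gamma)|<h(\gamma)$.*

*(c) If $y'\ne-y$ and $(y,y')\le-2$, then $h(y+y')\ne0$.*

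*Proof.* (a) Choose a positive system of the pencil on which $h\ge0$. In a finite pencil, consecutive heights satisfy $h_{i-1}+h_{i+1}=uh_i$ with $u<2$, so they are strictly concave. In an infinite pencil they strictly increase from each end. The second statement follows from (S2).

(b) The case $h(y)=0$ is trivial, so we may assume $h(y)>0$. If $h_y(\gamma)\le0$, then $y$ is between $\gamma$ and $-s_y\gamma$, and both have height at least $h(y)$. This contradicts (a). Hence $h(s_y\gamma)>-h(\gamma)$, and the second statement follows.

(c) In the infinite dihedral system generated by $y,y'$, all but finitely many roots between $y$ and $y'$ have the same sign. So $h$ has the same strict sign on almost all of them. Take $u=-(y,y')$. If $h(y+y')=0$, the roots $[i]y+[i-1]y'$ and $[i-1]y+[i]y'$ have opposite heights for every $i$, a contradiction. ∎

By (a), a pencil contains at most two roots of height $1$.

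## 3. Reduction to rank three

A *signing* of a finite set of roots $I=-I$ is a subset $E$ with $I=E\sqcup-E$. It is *realizable* if some functional is positive on it. It is *coherent* if its intersection with every plane is realizable. Following [BS], call $I$ *clean* if every coherent signing is realizable.

The main work is the following theorem, proved in Sections 4 and 5.

**Theorem 4.** *Let $\Psi$ be a root system of rank three. If some ball of $\Psi$ is not clean, then $\Psi$ contains three roots with products (1), any two of which generate a pencil of $\Psi$.*

Fix $h$ positive on $\Phi^+$ and taking distinct values on it. List $\Phi^+$ by increasing height as $\gamma_1,\gamma_2,\dots$, and put $I_n=\{\gamma_1,\dots,\gamma_n\}$.

Barkley and Speyer call an order *suitable* if its initial sections meet every rank three subsystem in a clean set. Working with symmetrizable crystallographic root systems, they conjectured that a suitable order always exists.

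**Corollary 5.** *For a symmetrizable Kac–Moody root system, with real roots rescaled to equal length, the order above is suitable.*

*Proof.* For any three roots, the product of their three pairwise products is a product of Cartan integers. For (1) it equals $-2\cos(\pi/m)\notin\mathbb Z$. Apply Theorem 4. ∎

For the rest of this section, assume that $\Phi$ has no exceptional triangle.

**Lemma 6.** *Let $B$ be biclosed in $I=I_{n-1}$, and let $\beta=\gamma_n$.*

*(a) If $\beta$ is not between two roots of $I\setminus B$, then $B\cup\{\beta\}$ is biclosed in $I_n$. If $\beta$ is not between two roots of $B$, then $B$ is biclosed in $I_n$.*

*(b) At least one of the two hypotheses in (a) holds.*

*Proof.* (a) By complementation it suffices to prove the first statement. The only possible violation is a root $y'\in I\setminus B$ between $\beta$ and some $y\in B$. By Lemma 3(a), $\beta$ is then not simple in this pencil, and the simple root $\alpha$ on the other side of $\beta$ lies in $I$. Since $B$ is closed, $\alpha\notin B$. But $\beta$ is between $y'$ and $\alpha$, contrary to the hypothesis.

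(b) In each pencil, $B$ is an initial or final segment of $I$ in angular order. Hence $B\cup-(I\setminus B)$ is coherent.

Suppose $\beta$ is between two roots of $B$ in a pencil $R$, and between two roots of $I\setminus B$ in a pencil $R'$. Then $R\ne R'$. Each pencil is generated by $\beta$ and one more root, so $R\cup R'$ generates a rank three subsystem $\Psi_0$.

Only finitely many rank three subsystems contain $\Psi_0$, because (S2) bounds the heights of their simple roots. Let $\Psi$ be a maximal one. A finite pencil $Q$ of $\Psi$ is parabolic in $\Psi$, so $\Psi$ is generated by $Q$ and one more root. By maximality, $Q$ is a whole pencil of $\Phi$, and is therefore parabolic in $\Phi$.

Theorem 4 now shows that the ball $\Psi\cap\pm I$ is clean. A functional realizing our signing on this ball is both positive and negative on $\beta$, a contradiction. ∎

**Proof of Theorem 1.** We first prove an extension property.

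> Let $A$ be coclosed and $Z\supseteq A$ closed. Any biclosed subset $B_k$ of $I_k$ with $A\cap I_k\subseteq B_k\subseteq Z$ extends to a biclosed set $B$ with $A\subseteq B\subseteq Z$.

For $n>k$, add $\gamma_n$ exactly when it lies in $A$ or is between two roots of $B_{n-1}$. In the first case, coclosedness of $A$ shows that $\gamma_n$ is not between two roots of $I_{n-1}\setminus B_{n-1}$. In the second case, Lemma 6(b) shows the same. By Lemma 6(a), every $B_n$ is biclosed in $I_n$. Also $B_n\subseteq Z$. Take $B=\bigcup B_n$.

Taking $k=0$ and $Z$ the closure of $A$ proves (L), since unions of biclosed sets are coclosed.

For (A), let $A\subset Z$ be biclosed sets differing in at least two roots. Let $\gamma_i,\gamma_n$ be the two lowest of these roots, with $i<n$. We claim that $(A\cap I_{n-1})\cup\{\gamma_n\}$ or $Z\cap I_{n-1}$ is biclosed in $I_n$.

Otherwise $\gamma_n$ is between two roots of $I_{n-1}\setminus A$, and between two roots of $Z\cap I_{n-1}$. Both pairs must contain $\gamma_i$. So there are roots $y\notin Z$ and $y'\in A$ on the side of $\gamma_n$ opposite to $\gamma_i$. If $y$ is the nearer to $\gamma_n$, then $Z$ is not closed. If $y'$ is the nearer, then $A$ is not coclosed. This proves the claim.

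The extension property now gives a biclosed set strictly between $A$ and $Z$. Thus covers differ by a single root.

A maximal chain is closed under unions and intersections. For each root, the largest member omitting it and the smallest member containing it form a cover. The chain therefore separates all roots, and it is the chain of initial sections of a total order. ∎

## 4. Two incompatible extensions

From now on all roots belong to the rank three system $\Psi$.

An *obstruction* consists of the following data:

- a regular $h\in\mathcal U$ with exactly two roots $\beta,v$ of height $1$;
- a signing $E$ of the ball $J=\{|h|<1\}$;
- functionals $\theta,\theta'$ in $\Omega=\{\eta:\eta>0\text{ on }E\}$ with $\theta(\beta)=\theta'(v)=0$.

We also require that a nonzero functional $P$ vanishing on $\beta$ and $v$ is nowhere zero on $E$, and takes both signs on $E$.

In an obstruction, $\beta$ and $v$ are the two lowest positive roots of their pencil. Hence $(\beta,v)\in\mathcal P$, and in particular $(\beta,v)\le0$.

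**Lemma 7.** *If some ball is not clean, there is an obstruction.*

*Proof.* Let $I$ be a smallest ball that is not clean. It spans the space. After perturbing and rescaling, we may assume that $I=\{|h|\le1\}$, that $\beta$ is the only root of height $1$, and that $h_\beta\ne0$.

Consider the set of $\eta\in\mathcal U$ with $\eta(\beta)=1$ and $\eta(\gamma)>1$ whenever $h(\gamma)>1$. It is convex and open in an affine plane. By Lemma 3(b) it contains $h+\sigma h_\beta$ for all $\sigma\ge0$, and for large $\sigma$ some root of $I$ has height above $1$.

Move from $h$ along a generic segment in this set towards such a point. Stop when another root $v\in I$ reaches height $1$. Distinct roots do so on distinct lines, by Lemma 3(a), so $v$ is unique. Rename this functional $h$.

Now $I=J\cup\{\pm\beta,\pm v\}$. The sets $J\cup\{\pm\beta\}$ and $J\cup\{\pm v\}$ are smaller balls, so they are clean. Take a coherent, nonrealizable signing of $I$, and let $E$ be its restriction to $J$. Each of the signs prescribed for $\beta$ and $v$ occurs on $\Omega$, but they never occur together. By convexity, $\Omega$ meets both $\beta^\perp$ and $v^\perp$.

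Suppose some $y\in E$ lies in the span of $\beta,v$. Then $\beta^\perp$ and $v^\perp$ cut the half-space $\{\eta(y)>0\}$ into three sectors, all of which meet $\Omega$. By coherence one of them has the prescribed signs, a contradiction.

So $P$ is nowhere zero on $E$. It takes both signs, since otherwise $P$ or $-P$ lies in the open set $\Omega$ and all four sign patterns occur. Finally, add a small multiple of $P$ to make $h$ regular. ∎

Write $\hat y=y/|P(y)|$.

**Lemma 8.** *In an obstruction, we can change the signs of $(E,\theta,\theta')$ and of $P$ so that the following hold. We have $\theta'(\beta)>0>\theta(v)$. Put*
$$D=\{y\in E:P(y)>0\},\qquad D'=\{y\in-E:P(y)>0\}.$$
*For all $y\in D$ and $y'\in D'$,*
$$\hat y-\hat y'=p\beta-p'v\quad\text{with }p,p'>0.\tag{2}$$
*Moreover, there are $z\in D$ and $z'\in D'$ of positive height with $(z,\beta)\le0$ and $(z',v)\le0$.*

*Proof.* Split $E=E^+\sqcup E^-$ by the sign of $P$. Neither $\theta$ nor $\theta'$ is a multiple of $P$, so $\theta(v)$ and $\theta'(\beta)$ are nonzero. For $e\in E^+$ and $e'\in E^-$, the vector $\hat e+\hat e'$ is a combination of $\beta$ and $v$. Applying $\theta'$ and $\theta$ shows that its coefficients have the signs of $\theta'(\beta)$ and $\theta(v)$. We may assume $\theta'(\beta)>0$.

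Suppose that also $\theta(v)>0$. Let $\mathcal K$ be the convex set of $\eta\in\mathcal U$ that are positive on every root of height $\ge1$. Put $\phi_\pm(\eta)=\min_{e\in E^\pm}\eta(\hat e)$. Then $\phi_++\phi_->0$ on $\mathcal K$.

By Lemma 3(b), $h_e\in\mathcal K$ for every $e\in E$. So the two closed subsets $\{\phi_\pm\le0\}$ of $\mathcal K$ are disjoint and nonempty. By connectedness, some $\eta\in\mathcal K$ lies in neither. This $\eta$ is regular, with positive system $E\cup\{h\ge1\}$.

For $e\in E^+$, the functional $h_e$ vanishes on $e$ and is positive on $E^-\cup\{h\ge1\}$. Hence $E^+$ contains a simple root for $\eta$. So does $E^-$. A positive combination of these two simple roots is a positive combination of the positive roots $\beta,v$. Thus the two pairs span the same plane, which contradicts $P\ne0$ on $E$. This proves $\theta(v)<0$, and (2) follows.

Now let $e$ minimize $(\theta+\theta')(\hat e)$ over $E^+$, or over $E^-$. We use Lemma 3(b) twice.

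- If $h(e)>0$, then $(e,\beta)\le0$. Otherwise $(e,\beta)e-\beta$ lies in $J$, is positive on $\theta$, and has a smaller value.
- If $h(e)<0$, then $(e,v)\ge0$. Otherwise $v-(e,v)e$ lies in $J$, is positive on $\theta'$, and has a smaller value.

For the two minimizers, $\hat e+\hat e'=p\beta-p'v$ has positive product with $\beta$ and negative product with $v$. So their heights have opposite signs. Choose the sign of $P$ so that the minimizer of positive height lies in $E^+$. Call it $z$, and let $z'$ be the negative of the other. ∎

Call such an obstruction *normalized*. The conditions are symmetric under exchanging $\beta\leftrightarrow v$, $\theta\leftrightarrow-\theta'$ and $D\leftrightarrow D'$.

**Lemma 9.** *In a normalized obstruction:*

*(a) $h_v>0$ on $D$, and $h_\beta>0$ on $D'$.*

*(b) The root $\beta$ is not simple, and some pencil through $\beta$ contains two roots of $D$. The same holds for $v$ and $D'$.*

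*(c) Let $h^*=h+\sigma P\in\mathcal U$ with $\sigma\ge0$. Let $f$ be a root with $h^*(f)=1$ and $P(f)<0$, and let $\eta\in\Omega$. If $\eta(\beta),\eta(v)\le0$, then $\eta(f)<0$. If $\eta(\beta),\eta(v)\ge0$, then $\eta(f)>0$.*

*Proof.* (a) The functional $h_v$ is positive on $z'$ and $\beta$, and vanishes on $v$. Apply (2), then symmetry.

(b) If $\beta$ were simple, (S2) would force $v,z,z'$ to have $\beta$-coefficient zero, contradicting (2).

So we can write $s_\beta=wsw^{-1}$ as a reduced product with $w\ne1$. Every inversion of $w$ is an inversion of $s_\beta$, and so has positive product with $\beta$. Hence $z$ and $v$ are not inversions of $w$.

Let $s'$ be a right descent of $w$, and let $s''$ be the third generator. Define $\eta$ to be $0$ on $w\alpha_s=\beta$ and on $w\alpha_{s'}$, and $1$ on $w\alpha_{s''}$. Then $\eta(z),\eta(v)\ge0$. They are not both zero, since $\beta,v,z$ is a basis. By (2), $\eta>0$ on $D'$.

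The pencil in $\ker\eta$ contains $-w\alpha_{s'}$, an inversion of $s_\beta$ different from $\beta$. So $\beta$ is not simple in that pencil, and its two simple roots lie in $J$. Signed so that $P>0$, both lie in $D$.

(c) Write $\hat f=\lambda\beta+\mu v-\hat z=\lambda'\beta+\mu'v-\hat z'$. The functional $h^*_\beta$ vanishes on $\beta$ and is positive on $f,v,z$, so $\mu>0$. Symmetrically $\lambda'>0$. By (2), $\lambda>\lambda'$ and $\mu'>\mu$. Now use $\eta(z)>0>\eta(z')$. ∎

**Proposition 10.** *Suppose an obstruction exists. Then there are a normalized obstruction with height function $h^-$ and ball $J$, a functional $h=h^-+\varepsilon P\in\mathcal U$ with $\varepsilon>0$, and a root $f$ such that:*

1. *$h(f)=1$, $P(f)<0$ and $\theta(f)<0<\theta'(f)$;*
2. *every root with $|h|<1$ lies in $J$;*
3. *the pencils through $f,\beta$ and through $f,v$ both contain roots with $|h|<1$.*

*Proof.* Choose a normalized obstruction minimizing $|J|$. Subject to this, minimize the number of roots $s_yy'$, with $y,y'\in J$, that vanish somewhere on the segment $[\theta,\theta']$. Both $\beta$ and $v$ are counted: each is nonsimple, so it is the image of a lower positive root under reflection in a lower simple root.

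Increase $\sigma$ from $0$ until a third root has height $1$ for $h^*=h+\sigma P$. Up to that moment no root crosses height $\pm1$, so $h^*\in\mathcal U$. Put
$$J^\circ=\{|h^*|<1\},\qquad T=\{h^*=1\}.$$
Then $J=J^\circ\cup\pm\{\gamma\in T:P(\gamma)>0\}$.

By Lemma 3(b), $h^*_\gamma$ is positive on $T\setminus\{\gamma\}$ for each $\gamma\in T$. So $T$ is the vertex set of a convex polygon. List its vertices with $P\le0$ in boundary order as $\beta=f_0,f_1,\dots,f_L=v$.

Put $\theta_\tau=(1-\tau)\theta+\tau\theta'$. By Lemma 9(c), each $\theta_\tau(f_i)$ is increasing in $\tau$, with a zero $\tau_i\in[0,1]$. For $0<\tau<1$ we have $\theta_\tau(\beta)>0>\theta_\tau(v)$. Convexity of the polygon therefore gives
$$0=\tau_0<\tau_1<\dots<\tau_L=1.$$

Choose $i<j$ such that the span of $f_i,f_j$ misses $J^\circ$, with $j-i$ minimal. The pair $(0,L)$ shows that such pairs exist. Let $P'$ vanish on $f_i,f_j$, be negative on the $f_l$ with $i<l<j$, and be positive on the rest of $T$.

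For small $\varepsilon>0$, we claim that
$$(h^*-\varepsilon P',\ f_i,\ f_j,\ \theta_{\tau_i},\ \theta_{\tau_j},\ P')$$
is a normalized obstruction. If $(i,j)=(0,L)$, this is clear, with the original $z,z'$.

Otherwise, its ball is $J^\circ\cup\pm(T\setminus\{f_i,\dots,f_j\})\supseteq J$. On this ball $P'$ is nowhere zero, and $\theta_{\tau_i},\theta_{\tau_j}$ have the same strict signs. Also $P'(\beta),P'(v)\ge0$, and $P'$ vanishes on some $f_l$ with $0<l<L$. By Lemma 9(c), neither $P'$ nor $-P'$ lies in $\Omega$. So we have an obstruction.

If its normalizing sign were $-P'$, take $\gamma\in T$ with $P'(\gamma)>0$. By Lemma 9(a), $(h^*-\varepsilon P')_{f_i}$ or $(h^*-\varepsilon P')_{f_j}$ would be negative on $\gamma$. For small $\varepsilon$ both are positive on $\gamma$. This proves the claim.

Suppose $j=i+1$. Apply Lemma 9(b) to the new obstruction. A pencil contains at most two roots of $T$, so its sets $D$ and $D'$ both meet $J^\circ$. Replacing its height function by $h^*+\varepsilon P'$ thus gives an obstruction with ball $J^\circ$.

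If $L=1$, then $J^\circ\subsetneq J$. If $L\ge2$, then $J^\circ\subseteq J$ and the new segment misses $\beta^\perp$ or $v^\perp$. Both contradict minimality.

Hence $j\ge i+2$. The new obstruction, with $h=h^*$ and $f=f_{i+1}$, has the required properties. ∎

## 5. The triangle

Fix data as in Proposition 10. To prove Theorem 4, it remains to find roots with products (1).

### 5.1 Coordinates

By Lemma 3(a), the roots between $f$ and $\beta$ have height above $1$, and those between $-f$ and $\beta$ have $|h|<1$. List the latter, with the two ends, as consecutive roots
$$-f=r_0,\quad x=r_1,\quad r_2,\quad\dots,\quad r_k=\beta.$$
If the pencil has order $m$, then $2\le k<m$, and $f,x$ generate it. Put $u=-(f,x)$. Thus $u=2\cos(\pi/m)$ if $m$ is finite, and $u\ge2$ otherwise. We have
$$r_i=[i-1]f+[i]x=\frac{[i]\beta-[k-i]f}{[k]}.$$
So $\theta(r_i)>0$ for $i<k$, and $h(r_i)\le0$ for $i\le k/2$.

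Put $t=[k]/[k-1]$ and $a=u-t=[k-2]/[k-1]$. Then $\beta$ is a positive multiple of $f+tx$. With $\varphi=2\cos(\pi/5)$, we will use these elementary bounds:

- If $k=2$, then $a=0$ and $t=u\ge1$.
- If $k=3$, then $u\ge\sqrt2$, $a=1/u\le1/\sqrt2\le t$, and $h(x)=-1/(u+1)$.
- If $k\ge4$, then $u\ge\varphi$ and $h(x)\le-1/u$.
- If $m<\infty$, then $t$ decreases with $k$, $t\ge1/u>1/2$, and $a\le u-1/u<3/2$.
- If $m=\infty$, then $t\ge k/(k-1)$ and $a<1$.

Define $x',r'_i,k',m',u',[i]',t',a'$ in the same way from $f$ and $v$. Then $f,x,x'$ is a basis, and $\theta(x)>0>\theta(x')$. Put $c=-(x,x')$ and $c_{ij}=-(r_i,r'_j)$. Then
$$c_{i1}=[i]c+[i-1]u',\qquad c_{ij}=[j]'c_{i1}+[j-1]'\bigl([i+1]-[i-1]\bigr).$$
For finite $m$, the last factor is $2\cos(i\pi/m)$.

### 5.2 Low vectors

Call a nonzero vector $y$ *low* if it is a nonnegative combination of $f,x,x'$ and $h(y)\le0$.

A functional that vanishes on $f$ and is positive on $\beta,v$ is positive on every low vector. This applies to $h_f$ and to $h+P/|P(f)|$. So for a low vector $y$ we have $P(y)>0$, and some functional on the segment $[h,h_f]\subset\mathcal U$ vanishes on $y$.

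**(L1)** *A low root $y$ lies in $J$. If $\theta(y)>0$, then $\theta(s_yv)>0$.*

Since $h_f(y)>0$, Lemma 3(b) excludes $h(y)\le-1$. So $y\in J$, and $h^-(y)<0$. If $\theta(y)>0$, then $y\in D$, and Lemma 9(a) gives $(y,v)<0$. Lemma 3(b) then gives $s_yv\in J$. Since $\theta'(s_yv)>0$, also $\theta(s_yv)>0$.

**(L2)** *If $y,y'$ are roots and $y+y'$ is low, then $(y,y')>-2$.*

This follows from Lemma 3(c). It is the Reading–Speyer finiteness argument.

**(L3)** *If $u,u'<2$ and $c\in\{0,1\}$, then any low vectors $y,y'$ satisfy $-(y,y')<\sqrt{(y,y)(y',y')}$.*

Here $f,x,x'$ is a simple system of an irreducible finite, affine or compact hyperbolic triangle group. The interior of its Tits cone contains $h_f$, and hence contains $\mathcal U$. In each of the three types, the form is positive definite on the kernel of any functional in that interior [H, §§6.4–6.8]. So all low vectors have positive norm. Apply this to the positive combinations of $y,y'$.

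### 5.3 Four inequalities

By (L2),
$$c_{ij}<2\qquad(1\le i\le k/2,\ \ 1\le j\le k'/2).\tag{3}$$

We have $s_x(f+t'x')=(f+tx)+(a+ct')x+t'x'$. By (L1) and symmetry,
$$a+ct'>0,\qquad a'+ct>0.\tag{4}$$

Since $(\beta,v)\le0$,
$$ut+u't'+ctt'\ge2.\tag{5}$$

By (3), $c<2$. If $c\le-2$, then (4) gives $t,t'<3/4$, so $u,u'<2$. The left side of (5) is then less than $2-2(1-t)(1-t')$, a contradiction. Thus $|c|<2$, and the pencil through $x,x'$ has finite order $n$.

Write $c=-2\cos(N\pi/n)$ with $0<N<n$. Put $\langle i\rangle=\sin(i\pi/n)/\sin(\pi/n)$ and $q=\langle N+1\rangle$. If $N=n-1$, then $q=0$ and $x,x'$ is a simple system of the pencil. Otherwise $q\ge1$. We claim that
$$a>qt'\quad\text{or}\quad a'>qt.\tag{6}$$

The consecutive roots $x=y_0,y_1,\dots,y_N=x'$ are low, so they lie in $J$. Choose $i$ with $\theta(y_i)>0>\theta(y_{i+1})$. By (L1), $\theta$ is positive on
$$s_{y_i}(f+t'x')-(f+tx)=\nu y_i+t'x'-tx,$$
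where $\langle N\rangle\nu=\langle N-i\rangle(u+ct')+\langle i\rangle(u'-2t')$. Expand this vector using
$$x=\langle i+1\rangle y_i-\langle i\rangle y_{i+1},\qquad x'=-\langle N-i-1\rangle y_i+\langle N-i\rangle y_{i+1}.$$
Its $y_{i+1}$-coefficient is positive, so its $y_i$-coefficient must be positive too. Now use the identities
$$\begin{aligned}
\langle N\rangle\langle i+1\rangle&=q\langle i\rangle+\langle N-i\rangle,\\
\langle N\rangle\langle N-i-1\rangle&=(c+q)\langle N-i\rangle-\langle i\rangle.
\end{aligned}$$
They show that $\langle N\rangle$ times the $y_i$-coefficient equals
$$\langle N-i\rangle(a-qt')+\langle i\rangle(a'-qt).$$
This proves (6).

### 5.4 The case $c<0$ is impossible

Put $\kappa=-c$. By (4), $k,k'\ge3$. Since $N<n/2$, one of the following holds:

- $N=1$, and $q=\kappa\in\{1,\sqrt2\}\cup[\varphi,2)$;
- $(N,n)=(2,5)$, with $\kappa=1/\varphi$ and $q=\varphi$;
- $q\ge2$.

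**Suppose $m$ and $m'$ are finite.** By (S1), $f,x$ extend to a simple system of $\Psi$. Let its other two products be $-p$ and $-p'$. The Gram determinants of $f,x,x'$ and of this simple system are $-2\Delta$ and $-2\Delta_0$, where
$$\Delta=u^2+u'^2+\kappa^2-uu'\kappa-4,\qquad \Delta_0=u^2+p^2+p'^2+upp'-4.$$
By (S2), $\Delta=e^2\Delta_0$ with $|e|\ge1$.

If $m\ne m'$, then $u'\in\{p,p'\}$ by (S1). So $\Delta\ge\Delta_0\ge u^2+u'^2-4>0$, which gives $\kappa\ge uu'>2$. Hence $m=m'$.

Now (6) gives $t+t'<u$, which is equivalent to $k+k'\ge m+3$. Assume $k\le k'$. Then $k\ge4$. The case $k=k'=m-1$ violates (5), so $m\ge6$.

Since $\Psi$ is irreducible, $\Delta\ge\Delta_0\ge u^2-3\ge0$. Thus $(1-\kappa)(u^2-1-\kappa)\ge0$, and so $\kappa\le1$.

It follows that $c_{21}\ge0$ and $c_{23}\ge u(u^2-2)$. For $m\ge7$ this exceeds $2$, so (3) gives $k'\le5$. Only $(m,k,k')=(7,5,5)$ and $(6,4,5)$ remain. In both, (6) gives $q<3/2$, so $\kappa=1$.

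- For $(7,5,5)$, we get $(\beta,v)=-2\cos(2\pi/7)\notin\mathcal P$, a contradiction.
- For $(6,4,5)$, we have $(r_2,x')=0$ and $s_{r_2}f=\beta$. So $s_{r_2}v$ is a positive combination of $\beta$ and $x'$. Then $\theta(s_{r_2}v)<0$, contradicting (L1).

**Suppose one order is infinite**, say $m'=\infty$. Then $t'>1>a'$, so (6) forces $m<\infty$ and $q<2$. Thus $q\kappa\ge1$.

Multiplying (4) and (6) gives $aa'>tt'$. Therefore
$$1<t'/a'<a/t<3,$$
which forces $k,k'\ge4$. The inequality $c_{22}<2$ now gives
$$\kappa uu'>u^2+u'^2-4\ge u^2u'/2.$$
So $\kappa>u/2>1/\varphi$. Since $\kappa t'<a<3/2$, we get $\kappa\in\{1,\sqrt2\}$. In particular $a>1$, which means $2k-3>m$. Hence $m\ge6$.

- Let $\kappa=1$. Then $c_{21}>0$ and $c_{23}>2$, so $k'\le5$ and $a>t'\ge5/4$. Thus $m\ge7$ and $k\ge6$. But $c_{31}=uu'-u^2+1>1$, so $c_{32}>2$, contradicting (3).
- Let $\kappa=\sqrt2$. Since $\sqrt2<a\le(m-k+2)/(m-k+1)$, we have $k=m-1$. Then $u-1/u>\sqrt2$, so $m\ge13$ and $k\ge12$. Using $[6]\le\frac65[5]$ and $[5]>3.7$, we get $c_{61}\ge(2-\frac65\sqrt2)[5]>1$. So $c_{62}>2$, contradicting (3).

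From now on $c\ge0$. By symmetry, assume $k\le k'$.

### 5.5 The case $k'\ge4$ is impossible

If $k\ge4$, then $c_{22}\ge u^2+u'^2-2>2$, contradicting (3). So $k\le3$. Also $c_{12}=u+cu'<2$.

Suppose $c>0$. Put $j=n-N$, so that $c=2\cos(j\pi/n)$ and $q=\langle j-1\rangle$.

- If $k=2$, then $c<1/\varphi$, so $2/5<j/n<1/2$. Hence $j\ge3$, $n\ge7$ and $q>1.8$.
- If $k=3$, then $c<(2-\sqrt2)/\varphi<2\cos(3\pi/7)$, so $3/7<j/n<1/2$. Hence $j\ge4$, $n\ge9$ and $q>2.5$.

In both cases $qt>3/2>a'$ and $qt'>a$, contradicting (6). So $c=0$ and $u<2$. By (4), $k=3$.

If $u'\ge2$, take the root $g=s_xs_{x'}f=f+ux+u'x'$. Then $(g,-x')=-u'$ and
$$h(g-x')\le\frac1{u+1}+\frac1{u'}-1<0.$$
This contradicts (L2).

If $u'<2$, apply (L3) to $f+(u+1)x$ and $f+u'x'$. It gives
$$u^2+u+u'^2-2<2\sqrt{u+2}<4.$$
The left side is at least $\sqrt2+\varphi^2>4$, a contradiction.

### 5.6 The case $k'\le3$

Now $a,a'\le1/\sqrt2\le t,t'$. So (6) forces $q=0$ and $k'=3$. Thus $x,x'$ generate their pencil, and $c=2\cos(\pi/n)$.

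Suppose $c=0$. Then $k=3$ by (4). The root $g=f+ux+u'x'$ is low, so it lies in $J$. By symmetry we may assume $\theta(g)>0$. Using $\beta=uf+(u^2-1)x$ and $v=u'f+(u'^2-1)x'$, we compute
$$s_gv=uu'\beta+(u^2u'^2-1)x'.$$
So $\theta(s_gv)<0$, contradicting (L1).

Hence $c\ge1$. The root $g=s_{x'}s_xf=f+ux+(u'+cu)x'$ is low. By (L2),
$$-(g,x)=cu'+(c^2-1)u<2.$$
This excludes $c\ge\sqrt2$. So $c=1$ and $u'<2$.

The root $y=-(x+x')$ satisfies $(g,y)=-u$. If $u\ge2$, then $g+y=f+(u-1)x+(u+u'-1)x'$ is low, contradicting (L2). So $u<2$.

Finally, apply (L3) to $x$ and $f+(u'+1)x'$. It gives $u+u'+1<2\sqrt{u'+2}$. Since $u'\ge\sqrt2$,
$$u<2-\bigl(\sqrt{u'+2}-1\bigr)^2<\sqrt2.$$
Therefore $u=1$.

We have shown that $(f,x)=(x,x')=-1$ and $(f,x')=-2\cos(\pi/m')$ with $4\le m'<\infty$. Each of the three pairs generates its pencil. This proves Theorem 4, and completes the proof of Theorem 1. ∎
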